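\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\BV}{\mathrm{BV}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dive}{div}

\begin{document}
\title[Removability is intrinsic]{Removability for Sobolev functions\\ is an intrinsic property}
\author{Claude}
\date{Autonomous unpublished manuscript}

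\begin{abstract}
We show that the removability of a compact set in $\R^n$ for $W^{1,p}$, and for continuous $W^{1,p}$-functions, depends only on the bi-Lipschitz type of the set as a metric space, and not on its embedding. For $p=n$ it depends only on the quasisymmetric type. In particular, the NED property and conformal removability are preserved by quasisymmetric maps that are defined only on the set.
\end{abstract}
\maketitle

\section{Introduction}

Let $n\ge2$ and $1\le p<\infty$. A compact set $A\subset\R^n$ of measure zero is removable for $W^{1,p}$ if deleting it from $\R^n$ does not enlarge the Sobolev space. It is removable for $CW^{1,p}$ if deleting it does not enlarge the class of Sobolev functions that are continuous in all of $\R^n$. The first notion goes back to Ahlfors and Beurling \cite{AB}. The second was used by Jones \cite{Jon} and Jones--Smirnov \cite{JS} to prove conformal removability.

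The known characterizations of removable sets concern the complement of $A$. They ask that it have the right condenser capacities \cite{Hed,VG}, that it support a Poincar\'e inequality \cite{Kos,BBL}, or that enough curves meet $A$ only countably often \cite{Nta26}. Conditions that can be read from the set itself, such as small Hausdorff measure, porosity \cite{Kos,KST} and Lahti's capacitary density condition \cite{Lah}, are sufficient but not necessary. Behind the search for a geometric description lies a basic question: \emph{does the geometry of $A$ determine its removability at all?}

By a change of variables, removability is preserved by bi-Lipschitz maps of $\R^n$, and for $p=n$ by quasiconformal maps of $\R^n$. But a bi-Lipschitz map between two sets usually has no such extension, and the complements need not even be homeomorphic. Some properties are known to be preserved nevertheless. V\"ais\"al\"a proved this for porosity \cite{V87} and for uniformity of the complement \cite{V88,V97}, and Semmes \cite{Sem} for the property of having measure zero. We answer the question affirmatively, for both kinds of removability and in all dimensions.

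\begin{theorem}\label{thm:main}
Let $A,A'\subset\R^n$ be compact, $n\ge2$, and let $f\colon A\to A'$ be a homeomorphism. Suppose that either
\begin{enumerate}
\item[(i)] $f$ is bi-Lipschitz and $1\le p<\infty$, or
\item[(ii)] $f$ is quasisymmetric and $p=n$.
\end{enumerate}
Then $A$ is removable for $W^{1,p}$ if and only if $A'$ is, and $A$ is removable for $CW^{1,p}$ if and only if $A'$ is.
\end{theorem}

No extension of $f$, and no regularity of the sets, is assumed.

Recall that $A$ is NED, respectively CNED, if the $n$-modulus of the curves joining two disjoint continua is unchanged when one discards the curves that meet $A$, respectively meet $A$ in uncountably many points (end points are disregarded). A planar set is conformally removable if every homeomorphism of the sphere that is conformal outside it is a M\"obius map. A compact set is NED if and only if it is removable for $W^{1,n}$ \cite{AB,Hed,VG}. By the recent preprint \cite{Nta26} of Ntalampekos, it is CNED if and only if it is removable for $CW^{1,n}$, and for $n=2$ this is also equivalent to conformal removability. These equivalences are used only to deduce the following from Theorem \ref{thm:main}.

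\begin{corollary}\label{cor:conformal}
Let $A,A'\subset\R^n$ be compact and quasisymmetrically equivalent. If $A$ is NED, then so is $A'$. If $A$ is CNED, then so is $A'$. If $n=2$ and $A$ is conformally removable, then so is $A'$.
\end{corollary}

The method also applies to sets of positive measure, where the counterpart of removability is the extension property.

\begin{theorem}\label{thm:extension}
Let $A,A'\subsetneq\R^n$ be closed and bi-Lipschitz equivalent, and let $1\le p<\infty$. Then $\R^n\setminus A$ is a $W^{1,p}$-extension set if and only if $\R^n\setminus A'$ is.
\end{theorem}

For the proofs we construct an operator that carries Sobolev functions on $\R^n\setminus A$ to Sobolev functions on $\R^n\setminus A'$ and preserves their singular part. It pushes a function forward by a family of non-injective extensions of $f$ and averages the results. It is bounded because the holes of $A$ correspond to holes of $A'$. It does not preserve continuity, and we repair this by truncating it on each level set separately.

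\section{Notation and definitions}

This section fixes the notation and the standing assumptions.

\subsection{Sobolev functions and removable sets}
We write $|E|$ for Lebesgue measure and $\chi_E$ for a characteristic function. The notation $s\lesssim t$ means $s\le Ct$, where $C$ depends only on $n$, $p$ and the constants $L,\alpha$ introduced below; $s\approx t$ means $s\lesssim t\lesssim s$. For an open set $\Om$, we denote by $W^{1,p}_b(\Om)$ the bounded functions in $W^{1,p}(\Om)$ that vanish outside a bounded set. They are dense in $W^{1,p}(\Om)$. We call $\Om$ a \emph{$W^{1,p}$-extension set} if every $u\in W^{1,p}(\Om)$ has an extension in $W^{1,p}(\R^n)$ of norm at most $C\|u\|_{W^{1,p}(\Om)}$, with $C$ independent of $u$.

\begin{definition}
A compact set $A\subset\R^n$ is \emph{removable for $W^{1,p}$} if $|A|=0$ and every $u\in W^{1,p}(\R^n\setminus A)$ belongs to $W^{1,p}(\R^n)$. It is \emph{removable for $CW^{1,p}$} if $|A|=0$ and this holds for those $u$ that are continuous in $\R^n$.
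\end{definition}

The requirement $|A|=0$ is no restriction, see \cite{Nta19}. Compact subsets of a removable set are removable in the same sense. Since $W^{1,p}(\R^n)$ is closed in $W^{1,p}(\R^n\setminus A)$ when $|A|=0$, in both definitions it suffices to consider $u\in W_b^{1,p}(\R^n\setminus A)$ with $0\le u\le1$.

For a function $v$, a vector field $\xi$, and a map $\psi=(\psi_1,\dots,\psi_n)$, let
\[
I(v,\xi;\psi):=\int_{\R^n}\big(v\det D\psi+\psi_1\det(\xi,\nabla\psi_2,\dots,\nabla\psi_n)\big)\,dx.
\]
If $\psi$ is smooth, the integrand equals $v\dive Y_\psi+\xi\cdot Y_\psi$, where $Y_\psi$ is the vector field corresponding to the form $\psi_1\,d\psi_2\wedge\dots\wedge d\psi_n$. Every field $\zeta e_i$ with $\zeta$ smooth is of this type, with $\psi_1=\pm\zeta$. Hence for $v,\xi\in L^1(\R^n)$ with bounded support,
\begin{equation}\label{eq:weak}
\xi=\nabla v\textrm{ weakly in }\R^n\quad\Longleftrightarrow\quad I(v,\xi;\psi)=0\textrm{ for all smooth }\psi.
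\end{equation}
By mollification, $I(v,\nabla v;\psi)=0$ then holds also for locally Lipschitz $\psi$, and if $v$ is smooth, for continuous $\psi\in W^{1,n}_{\loc}(\R^n;\R^n)$. If $\phi$ is smooth and $\Phi$ is differentiable at $x$, then with $y=\Phi(x)$,
\begin{equation}\label{eq:chain}
\det\big(\xi,\nabla(\phi_2\circ\Phi)(x),\dots,\nabla(\phi_n\circ\Phi)(x)\big)
=\det\big((\cof D\Phi(x))\xi,\nabla\phi_2(y),\dots,\nabla\phi_n(y)\big),
\end{equation}
where $\cof M$ is the cofactor matrix, equal to $(\det M)M^{-T}$ for invertible $M$.

\subsection{Quasisymmetric maps and scale functions}
A homeomorphism $f\colon A\to A'$ is \emph{quasisymmetric} if there is a homeomorphism $\eta$ of $[0,\infty)$ such that $|a-b|\le t|a-c|$ implies $|f(a)-f(b)|\le\eta(t)|f(a)-f(c)|$. Then $f^{-1}$ is also quasisymmetric. We use the following result.

\begin{theorem}[Semmes \cite{Sem}]\label{thm:Semmes}
If $A\subset\R^n$ is compact, $n\ge2$, and $f\colon A\to\R^n$ is a quasisymmetric embedding, then $|A|=0$ if and only if $|f(A)|=0$.
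\end{theorem}

A \emph{scale function} for a bijection $f\colon A\to A'$ is a function $\sigma\colon A\times(0,\infty)\to(0,\infty)$ such that, for some $L\ge1$ and $0<\alpha\le1$,
\begin{align}
L^{-1}t^{\alpha}\le\frac{\sigma(a,tr)}{\sigma(a,r)}&\le Lt^{1/\alpha}&&\textrm{for }t\ge1,\label{eq:S1}\\
\sigma(a,r)&\le L\sigma(b,r)&&\textrm{if }|a-b|\le r,\label{eq:S2}\\
L^{-1}\le\frac{|f(a)-f(b)|}{\sigma(a,|a-b|)}&\le L&&\textrm{if }a\ne b.\label{eq:S3}
\end{align}
A bi-Lipschitz map has the scale function $\sigma(a,r)=r$. The following consequences of \eqref{eq:S1}--\eqref{eq:S3} will be used repeatedly:
\begin{equation}\label{eq:compare}
\begin{gathered}
\sigma(a,r)\approx\sigma(a,\tilde r)\iff r\approx\tilde r,\qquad
|f(a)-f(b)|\lesssim\sigma(a,r)\iff|a-b|\lesssim r,\\
|a-b|\lesssim r\ \Longrightarrow\ \sigma(b,r)\approx\sigma(a,r).
\end{gathered}
\end{equation}
Let $\sigma'(f(a),s):=\sup\{r\colon\sigma(a,r)\le s\}$. Then $\sigma(a,\sigma'(f(a),s))\approx s$, and so by \eqref{eq:S1} and \eqref{eq:compare}, $\sigma'$ is a scale function for $f^{-1}$, with the same $\alpha$ and a larger $L$. In particular $f$ and $f^{-1}$ are continuous and preserve bounded sets. Moreover, $\sigma(a,r)\to0$ as $r\to0$, uniformly for $a$ in a bounded set.

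\subsection{Whitney covers}
Let $A,A'$ be nonempty closed proper subsets of $\R^n$, and put
\[
\Om:=\R^n\setminus A,\quad\Om':=\R^n\setminus A',\quad\delta:=\dist(\cdot,A),\quad\delta':=\dist(\cdot,A').
\]
Fix a Whitney cover of $\Om$ by balls $B_j=B(x_j,r_j)$ of bounded overlap, with $r_j=\delta(x_j)/10$. Fix also a partition of unity $\varphi_j\in C_c^\infty(B_j)$ with $\varphi_j\ge0$ and $|\nabla\varphi_j|\lesssim1/r_j$. Choose $a_j\in A$ with $|a_j-x_j|=10r_j$, and let
\[
s_j:=\sigma(a_j,r_j).
\]
For a bounded set $K$, let $J(K):=\{j\colon B_j\cap K\ne\emptyset\}$. For each $\eps>0$, only finitely many $j\in J(K)$ satisfy $r_j+s_j>\eps$. Finally, fix a nonnegative $\kappa\in C_c^\infty(B(0,1))$ with integral $1$.

\medskip
\emph{Except in Lemmas \ref{lem:scale} and \ref{lem:annuli} and in the proof of Theorem \ref{thm:main}, we assume that $f\colon A\to A'$ has a scale function $\sigma$, and that one of the following holds:}
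\[
\textrm{(I)}\quad\sigma(a,r)=r,\ \ 1\le p<\infty,\ \ q:=\infty;\qquad\qquad
\textrm{(II)}\quad p=n,\ \ q:=n.
\]

\section{Preliminary results}

We begin with the only topological ingredient. It is a form, at a single location and scale, of V\"ais\"al\"a's theorem \cite{V87} on the invariance of porosity.

\begin{lemma}\label{lem:holes}
There is $C_1=C_1(n,L,\alpha)\ge1$ such that for every $j$, some point $y_j\in B(f(a_j),C_1s_j)$ satisfies $\delta'(y_j)\ge s_j/C_1$. The balls $E_j:=B(y_j,s_j/(2C_1))$ have bounded overlap.
\end{lemma}

\begin{proof}
Conditions \eqref{eq:S1}--\eqref{eq:S3} are preserved when the two copies of $\R^n$ are translated and dilated independently. Suppose the first claim fails. Then for each $m\in\N$ there is a bijection $f_m\colon Z_m\to Z_m'$, having a scale function $\sigma_m$ with constants $L,\alpha$, such that $f_m(0)=0$, $\sigma_m(0,1)=1$, the set $Z_m$ omits a ball $B(z_m,10)$ with $|z_m|=10$, and every point of $B(0,m)$ is within distance $1/m$ of $Z_m'$.

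Using the scale function of $f_m^{-1}$, we get for $y,y'\in Z_m'\cap B(0,R)$ that
\[
C_R^{-1}|y-y'|^{1/\alpha}\le|f_m^{-1}(y)-f_m^{-1}(y')|\le C_R|y-y'|^\alpha,
\]
with $C_R$ independent of $m$. We also get $|f_m^{-1}(y)|\gtrsim|y|^\alpha$ for $|y|\ge1$. For $y\in\R^n$, let $g_m(y)$ be the image under $f_m^{-1}$ of a point of $Z_m'$ at distance at most $\dist(y,Z'_m)+1/m$ from $y$. By a diagonal argument, along a subsequence $z_m\to z$ and $g_m$ converges pointwise to a map $g\colon\R^n\to\R^n$. By the above estimates, $g$ is continuous, injective and proper. Its image is thus closed, and it is open by invariance of domain. So $g$ is surjective. But $g$ omits $B(z,10)$, a contradiction.

If $y\in E_i\cap E_j$, then $s_i\approx\delta'(y)\approx s_j$ and $|f(a_i)-f(a_j)|\lesssim s_j$. By \eqref{eq:compare}, $|a_i-a_j|\lesssim r_j$ and $r_i\approx r_j$. For a fixed $j$, only boundedly many Whitney balls $B_i$ have these properties.
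\end{proof}

Define
\[
F:=\sum_j\varphi_jf(a_j),\qquad\rho:=\sum_j\varphi_js_j\qquad\textrm{in }\Om,
\]
and $F:=f$, $\rho:=0$ on $A$. For $|z|\le1$, let
\[
F_z:=F+\rho z.
\]
Each $F_z$ extends $f$ and is smooth in $\Om$. If $B_i\cap B_j\ne\emptyset$, then $s_i\approx s_j$ and $|f(a_i)-f(a_j)|\lesssim s_j$ by \eqref{eq:compare}. Hence
\begin{equation}\label{eq:local}
|F-f(a_j)|\lesssim s_j,\qquad\rho\approx s_j,\qquad|DF_z|\lesssim s_j/r_j\qquad\textrm{in }B_j.
\end{equation}
We fix $C_0\approx1$ so large that the ball
\[
B_j':=B(f(a_j),C_0s_j)
\]
contains $E_j$ and $F_z(B_j)$ for all $|z|\le1$. The balls $B_j'$ may have unbounded overlap, but the following standard estimates for sparse families hold.

\begin{lemma}\label{lem:sums}
For $1<t<\infty$, $h\in L^t(\R^n)$, numbers $c_j\ge0$, and bounded sets $K$, we have
\begin{gather}
\sum_j|B_j'|\Big(\fint_{B_j'}|h|\,dy\Big)^t\le C(n,t,L,\alpha)\int_{\R^n}|h|^t\,dy,\label{eq:Carleson}\\
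\int_{\R^n}\Big(\sum_jc_j\chi_{B_j'}\Big)^pdy\lesssim\sum_jc_j^ps_j^n,\qquad\qquad\sum_{j\in J(K)}s_j^n<\infty.\label{eq:sparse}
\end{gather}
\end{lemma}

\begin{proof}
The mean of $|h|$ over $B_j'$ is at most the uncentered maximal function of $h$ at any point of $E_j$, and $|E_j|\approx|B_j'|$. So \eqref{eq:Carleson} follows from Lemma \ref{lem:holes} and the maximal theorem. The first part of \eqref{eq:sparse} is trivial for $p=1$. For $p>1$, integrate $\sum_jc_j\chi_{B_j'}$ against $h\in L^{p/(p-1)}(\R^n)$ and use H\"older's inequality and \eqref{eq:Carleson}. The second part holds because the balls $E_j$, $j\in J(K)$, have bounded overlap and lie in a bounded set.
\end{proof}

\begin{lemma}\label{lem:F}
The maps $F_z$ are continuous in $\R^n$ and belong to $W^{1,q}_{\loc}(\R^n;\R^n)$. In case {\rm(I)} they are Lipschitz with constant $\lesssim1$.
\end{lemma}

\begin{proof}
Let $a\in A$ and $|x-a|\le r$. If $x\in B_j$, then $r_j\le r$ and $|a_j-a|\lesssim r$. Thus \eqref{eq:compare} and \eqref{eq:local} give
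\begin{equation}\label{eq:osc}
|F_z(x)-f(a)|\lesssim\sigma(a,r),
\end{equation}
and this also holds for $x\in A$. Continuity follows. In case (I), \eqref{eq:local} and \eqref{eq:osc} give the Lipschitz bound.

In case (II), fix a bounded set $K$. By \eqref{eq:local} and \eqref{eq:sparse}, $|DF_z|^n$ is integrable over bounded subsets of $\Om$. So the mollifications $F_z^\eps$ at scale $\eps<1$ have derivatives bounded in $L^n(K\cap\{\delta\ge2\eps\})$, uniformly in $\eps$. Take a maximal $\eps$-separated subset of $A$. The balls $B(a,3\eps)$ centered in it cover $\{\delta<2\eps\}$, and $|DF_z^\eps|\lesssim\sigma(a,\eps)/\eps$ in $B(a,3\eps)$ by \eqref{eq:osc}. Therefore
\[
\int_{K\cap\{\delta<2\eps\}}|DF_z^\eps|^n\,dx\lesssim\sum_a\sigma(a,\eps)^n,
\]
where we sum over the centers for which $B(a,3\eps)$ meets $K$. By \eqref{eq:S1} and \eqref{eq:S3}, the balls $B(f(a),\sigma(a,\eps)/(2L^2))$ are disjoint. They lie in a fixed bounded set, so the sum is bounded uniformly in $\eps$. The claim follows by weak compactness.
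\end{proof}

We denote by $F'$ the extension of $f^{-1}$ obtained by the same construction. Lemma \ref{lem:F} applies to it as well.

Let $\mathcal A$ be the class of continuous maps $\psi\colon\R^n\to\R^n$ that are weakly differentiable in $\Om$, with $D\psi\in L^q(K\cap\Om)$ for every bounded $K$. We say that $\psi^m\to\psi$ in $\mathcal A$ if the convergence is locally uniform in $\R^n$, and if on each such set $K\cap\Om$ the derivatives converge boundedly a.e.\ in case (I), and in $L^n$ in case (II). For $u\in W_b^{1,p}(\Om)$ and $\psi\in\mathcal A$, define
\[
S_u(\psi):=I(\chi_\Om u,\chi_\Om\nabla u;\psi).
\]
This is linear in each component of $\psi$. By dominated convergence or H\"older's inequality, it is finite and continuous with respect to convergence in $\mathcal A$. By \eqref{eq:weak}, $S_u$ is the obstruction to $\chi_\Om u$ being a Sobolev function in $\R^n$.

\begin{lemma}\label{lem:trace}
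The number $S_u(\psi)$ depends only on the restriction of $\psi\in\mathcal A$ to $A$.
\end{lemma}

\begin{proof}
By multilinearity, it suffices to show that $S_u(\psi)=0$ if some component $\psi_i$ vanishes on $A$. The functions $(|\psi_i|-\eps)_+\sgn\psi_i$ vanish near $A$, and replacing $\psi_i$ by them gives maps that converge to $\psi$ in $\mathcal A$ as $\eps\to0$. So we can assume that $\psi_i$ vanishes near $A$. The integrand is then supported in a compact subset of $\Om$, and by mollifying near this set we can assume that $\psi$ is smooth. Now $uY_\psi$ has compact support in $\Om$, and $S_u(\psi)=\int_\Om\dive(uY_\psi)\,dx=0$.
\end{proof}

For a continuous map $\phi\in W^{1,q}_{\loc}(\R^n;\R^n)$, let
\[
P\phi(x):=\int_{\R^n}\kappa(z)\phi(F_z(x))\,dz.
\]

\begin{lemma}\label{lem:P}
We have $P\phi\in\mathcal A$ and $P\phi=\phi\circ f$ on $A$. If $\phi^m$ are standard mollifications of $\phi$, then $P\phi^m\to P\phi$ in $\mathcal A$.
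\end{lemma}

\begin{proof}
Clearly $P\phi$ is continuous, equals $\phi\circ f$ on $A$, and $P\phi^m\to P\phi$ locally uniformly. In $\Om$, $P\phi(x)$ is the mollification of $\phi$ at scale $\rho(x)$ evaluated at $F(x)$, so it is smooth. By \eqref{eq:local} we have, first for smooth $\phi$ and then by approximation,
\[
|D(P\phi)|\lesssim\frac{s_j}{r_j}\fint_{B_j'}|D\phi|\,dy\qquad\textrm{in }B_j.
\]
Let $K$ be bounded. Then so is $K':=\bigcup_{j\in J(K)}B_j'$. In case (I), the claims follow by applying the estimate to $\phi$, $\phi^m$ and $\phi-\phi^m$. In case (II), \eqref{eq:Carleson} gives $\|D(P\phi)\|_{L^n(K\cap\Om)}\lesssim\|D\phi\|_{L^n(K')}$, and we apply this to $\phi$ and $\phi-\phi^m$.
\end{proof}

A quasisymmetric map need not have a scale function, since the set may have very wide empty annuli. The last two lemmas deal with this. For a compact set $A$ and $k\in\N$, let $A_k$ be the set of points $a\in A$ such that
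\[
A\cap\{x\colon r/20\le|x-a|\le r\}\ne\emptyset\qquad\textrm{for all }0<r\le1/k.
\]
The set $A_k$ is compact.

\begin{lemma}\label{lem:scale}
If $A$ is compact, $f\colon A\to A'$ is quasisymmetric, and $A_k\ne\emptyset$, then $f|_{A_k}\colon A_k\to f(A_k)$ has a scale function.
\end{lemma}

\begin{proof}
Let $r_0:=1/k$. For $a\in A_k$ and $r\le r_0$, put
\[
\sigma(a,r):=\max\{|f(b)-f(a)|\colon b\in A,\ |b-a|\le r\},
\]
and for $r>r_0$ put $\sigma(a,r):=\sigma(a,r_0)r/r_0$. If $t\ge1$ and $tr\le r_0$, then comparison with points of $A$ in the annuli of outer radii $r$ and $tr$ gives
\[
\sigma(a,tr)\le\eta(20t)\sigma(a,r),\qquad\sigma(a,r)\le\eta(20/t)\sigma(a,tr).
\]
Fix $t>1$ with $\eta(20/t)\le1/2$ and iterate. This gives \eqref{eq:S1} for radii up to $r_0$, and hence for all radii. If $|a-b|\le r\le r_0/2$, then $\sigma(a,r)\le2\sigma(b,2r)$, which gives \eqref{eq:S2}. If $|a-b|\le r_0$, then
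\[
|f(a)-f(b)|\le\sigma(a,|a-b|)\le\eta(1)|f(a)-f(b)|,
\]
which is \eqref{eq:S3}. The remaining cases follow from compactness. Indeed, $\sigma(a,r)/r$ for $r\ge r_0/2$ and $|f(a)-f(b)|/|a-b|$ for $|a-b|\ge r_0$ are bounded away from $0$ and $\infty$.
\end{proof}

The next lemma is a relative form of the removability of porous sets, compare \cite{KST,Lah}.

\begin{lemma}\label{lem:annuli}
Let $A$ be compact with $|A|=0$. If every $A_k$ is removable for $W^{1,p}$, then so is $A$. The same holds for $CW^{1,p}$.
\end{lemma}

\begin{proof}
Let $u\in W^{1,p}_b(\R^n\setminus A)$ with $0\le u\le1$, and fix $k$. For each $a\in A\setminus A_k$ there is $t\le1/(20k)$ such that $A$ does not meet $\{t\le|x-a|\le20t\}$. By the $5$-covering theorem we can select such pairs $(b_i,t_i)$ so that the balls $B(b_i,3t_i)$ are disjoint and the balls $B(b_i,15t_i)$ cover $A\setminus A_k$. Then already the balls $B(b_i,t_i)$ cover $A\setminus A_k$.

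The family $\{B(b_i,3t_i)\}$ is locally finite in $\R^n\setminus A_k$. Indeed, a point at which it accumulates belongs to $A$ and to none of the balls $B(b_i,t_i)$, and hence to $A_k$.

Let $c_i$ be the mean of $u$ over the annulus $\{t_i<|x-b_i|<2t_i\}$. Let $0\le\zeta_i\le1$ be smooth, equal to $0$ near $\overline B(b_i,t_i)$ and to $1$ outside $B(b_i,2t_i)$, with $|\nabla\zeta_i|\le C(n)/t_i$. Define $u_k:=c_i+\zeta_i(u-c_i)$ in $B(b_i,3t_i)$, and $u_k:=u$ elsewhere. Then $0\le u_k\le 1$, and $u_k=u$ outside $U_k:=\{\delta<1/k\}$. By local finiteness and the Poincar\'e inequality on the annuli, $u_k\in W^{1,p}(\R^n\setminus A_k)$ and
\[
\|\nabla u_k\|_{L^p(U_k)}\le C(n,p)\|\nabla u\|_{L^p(U_k)}.
\]
If $u$ is continuous in $\R^n$, then so is $u_k$, because $t_i\to0$ when there are infinitely many balls. Thus $u_k\in W^{1,p}(\R^n)$ by assumption. Since $|U_k|\to0$, we have $u_k\to u$ and $\nabla u_k\to\nabla u$ in $L^p(\R^n)$. So $u\in W^{1,p}(\R^n)$.
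\end{proof}

\section{Proof of Theorem \ref{thm:main}}

In this section we prove Theorem \ref{thm:main} and then Theorem \ref{thm:extension}.

For $x\in\Om$ and $y\in\R^n$, let $z:=(y-F(x))/\rho(x)$ and $M:=DF(x)+z\otimes\nabla\rho(x)$. Thus $F_z(x)=y$ and $M=DF_z(x)$. Define
\[
k_0(x,y):=\frac{\kappa(z)}{\rho(x)^n}\det M,\qquad k_1(x,y):=\frac{\kappa(z)}{\rho(x)^n}\cof M.
\]
These kernels are smooth in $\Om\times\R^n$, and by \eqref{eq:local},
\begin{equation}\label{eq:kernels}
|k_0(x,y)|\lesssim\frac{\chi_{B_j'}(y)}{|B_j|},\qquad|k_1(x,y)|\lesssim\frac{r_j}{s_j}\frac{\chi_{B_j'}(y)}{|B_j|}\qquad\textrm{for }x\in B_j.
\end{equation}
For a bounded measurable function $u$ vanishing outside a bounded set $K$, let
\[
T_0u(y):=\int_\Om k_0(x,y)u(x)\,dx,\qquad T_1u(y):=\int_\Om k_1(x,y)\,dDu(x),
\]
where for $T_1$ we assume also $u\in\BV_{\loc}(\Om)$. Taking $K$ closed, we get from \eqref{eq:kernels} that
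\begin{equation}\label{eq:pointwise}
|T_0u|\lesssim\sum_{j\in J(K)}\chi_{B_j'}\fint_{B_j}|u|\,dx,\qquad
|T_1u|\lesssim Gu:=\sum_{j\in J(K)}\frac{r_j}{s_j}\frac{\|Du\|(B_j)}{|B_j|}\chi_{B_j'}.
\end{equation}
The function $N:=\sum_{j\in J(K)}\chi_{B_j'}$ has bounded support, and it is in $L^p(\R^n)$ by \eqref{eq:sparse}. In particular $T_0u\in L^p(\R^n)$.

A compact subset of $\Om'$ meets only finitely many $B_j'$ with $j\in J(K)$. Hence $N$ is locally bounded in $\Om'$, and $T_0u$ and $T_1u$ are smooth there.

\begin{proposition}\label{prop:transfer}
For $u\in\BV_{\loc}(\Om)$ as above, $\nabla T_0u=T_1u$ in $\Om'$. If $u\in W^{1,p}_b(\Om)$, then
\begin{equation}\label{eq:bound}
\|Gu\|_{L^p(\R^n)}\lesssim\|\nabla u\|_{L^p(\Om)},
\end{equation}
in case {\rm(I)} also $\|T_0u\|_{L^p(\R^n)}\lesssim\|u\|_{L^p(\Om)}$, and for every smooth $\phi\colon\R^n\to\R^n$,
\begin{equation}\label{eq:identity}
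I(T_0u,T_1u;\phi)=S_u(\phi\circ F)=S_u(P\phi).
\end{equation}
\end{proposition}

\begin{proof}
Let $u\in W^{1,p}_b(\Om)$. By \eqref{eq:sparse} and Jensen's inequality,
\[
\int_{\R^n}(Gu)^p\,dy\lesssim\sum_j\Big(\frac{s_j}{r_j}\Big)^{n-p}\int_{B_j}|\nabla u|^p\,dx.
\]
The factors $(s_j/r_j)^{n-p}$ equal $1$ in both cases (I) and (II), and \eqref{eq:bound} follows. The bound for $T_0u$ in case (I) is obtained in the same way.

Insert the definitions of $T_0u$ and $T_1u$ into $I(T_0u,T_1u;\phi)$. For fixed $x$, substitute $y=F_z(x)$, so that $dy=\rho(x)^n\,dz$. By the chain rule and \eqref{eq:chain}, we get
\begin{equation}\label{eq:average}
I(T_0u,T_1u;\phi)=\int_{\R^n}\kappa(z)\Big(\int_\Om u\dive Y_{\phi\circ F_z}\,dx+\int_\Om Y_{\phi\circ F_z}\cdot dDu\Big)dz.
\end{equation}
Fubini's theorem applies by \eqref{eq:kernels}, since $N$ and $Gu$ are integrable and have bounded support. The expression in parentheses is $S_u(\phi\circ F_z)$. The maps $\phi\circ F_z$ and $P\phi$ belong to $\mathcal A$ and agree on $A$. So \eqref{eq:identity} follows from Lemma \ref{lem:trace}.

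Finally, let $u\in\BV_{\loc}(\Om)$ and $\phi_1\in C_c^\infty(\Om')$. Only finitely many balls $B_j$ now contribute, so \eqref{eq:average} remains valid. The field $Y_{\phi\circ F_z}$ is smooth in $\Om$ and vanishes near $A$. Hence the expression in parentheses is zero by integration by parts. This shows that $\nabla T_0u=T_1u$ in $\Om'$.
\end{proof}

Thus $T_0$ maps $W^{1,p}_b(\Om)$ into $W^{1,p}(\Om')$. Next we show that it cannot destroy a singularity.

\begin{proposition}\label{prop:faithful}
Suppose $|A|=|A'|=0$ and $u\in W^{1,p}_b(\Om)$. If $T_0u\in W^{1,p}(\R^n)$, then $u\in W^{1,p}(\R^n)$.
\end{proposition}

\begin{proof}
Since $|A'|=0$, the weak gradient of $T_0u$ in $\R^n$ is $T_1u$. By \eqref{eq:weak} and \eqref{eq:identity}, $S_u(P\phi)=0$ for all smooth $\phi$. By Lemma \ref{lem:P}, the same holds for all continuous $\phi\in W^{1,q}_{\loc}(\R^n;\R^n)$. Given a smooth $\psi$, we may by Lemma \ref{lem:F} take $\phi:=\psi\circ F'$. Then $P\phi=\psi\circ f^{-1}\circ f=\psi$ on $A$, and so $S_u(\psi)=0$ by Lemma \ref{lem:trace}. Now \eqref{eq:weak} gives the result.
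\end{proof}

This suffices for removability for $W^{1,p}$. For $CW^{1,p}$ we need the following, because $T_0u$ need not be continuous when $u$ is.

\begin{proposition}\label{prop:continuous}
Suppose that $A$ is compact with $|A|=0$, and that $A'$ is removable for $CW^{1,p}$. Let $u\in W^{1,p}_b(\Om)$ be continuous in $\R^n$, with $0\le u\le1$. Then $T_0u\in W^{1,p}(\R^n)$.
\end{proposition}

\begin{proof}
For $0<t<1$, let $v_t:=T_0\chi_{\{u>t\}}$. In $\Om'$ we have $|v_t|\lesssim N$ and $T_0u=\int_0^1v_t\,dt$.

\emph{Claim.} If $a\in A$ and $t\ne u(a)$, then $v_t(y)$ has a limit as $y\to f(a)$ within $\Om'$.

First let $H$ be a compact set with $a\notin H$. Then some neighborhood of $f(a)$ meets only finitely many $B_j'$ with $j\in J(H)$. Otherwise there would be a sequence of distinct $j\in J(H)$ with $\dist(f(a),B_j')\to0$. Along it $r_j,s_j\to0$, so $f(a_j)\to f(a)$ and $a_j\to a$, which forces $a\in H$. Consequently, if $g$ is bounded, has bounded support and vanishes near $a$, then $T_0g$ is smooth near $f(a)$. This proves the claim when $u(a)<t$.

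If $u(a)>t$, write $\chi_{\{u>t\}}=\zeta+g$, where $\zeta\in C_c^\infty(\R^n)$ equals $1$ near $a$, and $g$ vanishes near $a$. It remains to consider $T_0\zeta$. Since $|A|=0$ and $F\in W^{1,n}_{\loc}(\R^n;\R^n)$, we have
\[
S_\zeta(\phi\circ F)=I(\zeta,\nabla\zeta;\phi\circ F)=0\qquad\textrm{for all smooth }\phi.
\]
By \eqref{eq:identity} and \eqref{eq:weak}, $T_1\zeta$ is the weak gradient of $T_0\zeta$ in all of $\R^n$. As $\nabla\zeta$ vanishes near $a$, the previous paragraph shows that $T_1\zeta$ is bounded near $f(a)$. So near $f(a)$, the function $T_0\zeta$ agrees with a Lipschitz function a.e., and by continuity everywhere in $\Om'$. The claim is proved.

Now define, for $m\in\N$,
\[
w_m(y):=\int_0^1\max\{-m,\min\{m,v_t(y)\}\}\,dt,\qquad y\in\Om'.
\]
By the claim and dominated convergence, $w_m$ has a limit at every point of $A'$. Since $\Om'$ is dense, $w_m$ extends to a continuous function on $\R^n$. The functions $v_t$ are locally Lipschitz in $\Om'$, uniformly in $t$. For a.e.\ $t$ we have $\chi_{\{u>t\}}\in\BV_{\loc}(\Om)$. By Proposition \ref{prop:transfer}, \eqref{eq:pointwise}, and the coarea formula in each ball $B_j$,
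\[
|\nabla w_m|\le\int_0^1|\nabla v_t|\,dt\lesssim\int_0^1G\chi_{\{u>t\}}\,dt=Gu\qquad\textrm{a.e. in }\Om'.
\]
Moreover $|w_m|\lesssim N$. Thus $w_m\in W^{1,p}(\Om')$, and the removability of $A'$ gives $w_m\in W^{1,p}(\R^n)$.

Since $N$ is locally bounded in $\Om'$, on each compact subset of $\Om'$ we have $w_m=T_0u$ for large $m$. By dominated convergence, $w_m\to T_0u$ in $W^{1,p}(\Om')$. As $|A'|=0$, it follows that $T_0u\in W^{1,p}(\R^n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By symmetry, it is enough to assume that $A'$ is nonempty and removable in one of the two senses, and to show that $A$ is removable in the same sense. We have $|A|=0$; in case (ii) this is Theorem \ref{thm:Semmes}.

Suppose first that $f$ has a scale function and that (I) or (II) holds. Let $u\in W^{1,p}_b(\Om)$ with $0\le u\le1$. If $A'$ is removable for $W^{1,p}$, then $T_0u\in W^{1,p}(\R^n)$ by Proposition \ref{prop:transfer}. If $A'$ is removable for $CW^{1,p}$ and $u$ is continuous in $\R^n$, the same holds by Proposition \ref{prop:continuous}. In either case, $u\in W^{1,p}(\R^n)$ by Proposition \ref{prop:faithful}. This proves the theorem in case (i).

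In case (ii), each $f(A_k)$ is removable, being a compact subset of $A'$. By Lemma \ref{lem:scale} and the previous paragraph, each $A_k$ is removable. Then so is $A$, by Lemma \ref{lem:annuli}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:extension}]
We may assume that the sets are nonempty, so that we are in case (I). Suppose $\Om'$ is an extension set. Below, $C$ may also depend on its extension constant. It suffices to extend each $u\in W^{1,p}_b(\Om)$ with norm at most $C\|u\|$, where $\|u\|:=\|u\|_{W^{1,p}(\Om)}$. Indeed, a general $u$ is the sum of a series of such functions whose norms add up to at most $2\|u\|$.

By Proposition \ref{prop:transfer}, $T_0u|_{\Om'}$ has an extension $w\in W^{1,p}(\R^n)$ of norm at most $C\|u\|$. After multiplying by a cutoff function, we can assume that $w$ has bounded support. Then $g:=T_0u-w$ and $\theta:=T_1u-\nabla w$ vanish a.e.\ outside $A'$, and their $L^p$-norms are at most $C\|u\|$.

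By Lemma \ref{lem:P} and dominated convergence, the equality $I(T_0u,T_1u;\phi)=S_u(P\phi)$ holds for all locally Lipschitz $\phi$. Take $\phi=\psi\circ F'$ with $\psi$ smooth. Since $P\phi=\psi$ on $A$ and $I(w,\nabla w;\phi)=0$, Lemma \ref{lem:trace} gives
\[
S_u(\psi)=I(g,\theta;\psi\circ F').
\]
The Lipschitz map $F'$ equals $f^{-1}$ on $A'$. At density points of $A'$ where $F'$ is differentiable, we therefore have $|\det DF'|\approx1$. Define on $A$
\[
\tilde g:=(g\sgn\det DF')\circ f,\qquad\tilde\theta:=\Big(\frac{(\cof DF')\theta}{|\det DF'|}\Big)\circ f,
\]
and extend both by zero. Their $L^p$-norms are at most $C\|u\|$. By \eqref{eq:chain} and the area formula, $I(g,\theta;\psi\circ F')=I(\tilde g,\tilde\theta;\psi)$. Hence by \eqref{eq:weak}, the function $\chi_\Om u-\tilde g$ has the weak gradient $\chi_\Om\nabla u-\tilde\theta$ in $\R^n$. This is the required extension.
\end{proof}

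\section{Discussion}

We close with some consequences, a comparison with earlier work, and the limits of the results.

By Theorem \ref{thm:main}, any criterion for removability or non-removability needs to be verified only for one copy of the set, which we are free to choose. Here are two instances.

\begin{corollary}
Let $A\subset\R^n$ be compact.
\begin{enumerate}
\item[(a)] Suppose some bi-Lipschitz copy of $A$ in $\R^n$ has projections of measure zero on all coordinate hyperplanes. Then $A$ is removable for $W^{1,p}$ for all $1\le p<\infty$.
\item[(b)] Suppose some quasisymmetric copy of $A$ in $\R^n$ has $\sigma$-finite $\mathcal H^{n-1}$-measure. Then $A$ is removable for $CW^{1,n}$, and hence for quasiconformal homeomorphisms of $\R^n$. This applies in particular to every quasisymmetric image in $\R^n$ of a compact subset of $\R^{n-1}$.
\end{enumerate}
\end{corollary}

\begin{proof}
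Almost every line parallel to a coordinate axis misses the copy in (a), and meets it in a countable set in (b), see \cite[Sections 30 and 35]{V71}. So the copy is removable in the respective sense, by absolute continuity on lines. Now apply Theorem \ref{thm:main}.
\end{proof}

Next we comment on the origin of the ideas. The functional $S_u$ is a flat $(n-1)$-chain supported in $A$, and we test it against $n$-tuples of functions as in the theory of metric currents \cite{AK}. For $p=1$ and functions that are not required to be continuous, Theorem \ref{thm:main}(i) can be derived from the classical fact that flat chains can be pushed forward by Lipschitz maps \cite[4.1.14--4.1.18]{Fed}. For $p>1$ the push-forward by a single extension of $f$ need not be in $L^p$. Averaging over perturbations is a classical remedy, familiar from the Federer--Fleming deformation theorem. What makes it work here, for arbitrary sets and also for quasisymmetric maps, is Lemma \ref{lem:holes}. We are not aware of earlier results of the type of Theorem \ref{thm:main}(ii), or of any for $CW^{1,p}$. For bounded analytic functions, the bi-Lipschitz invariance of removability is a theorem of Tolsa \cite{Tol}, proved by entirely different methods.

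Haj\l asz, Koskela and Tuominen \cite{HKT} showed that for $1<p<\infty$, the extension property depends only on the bi-Lipschitz type of the domain. Theorem \ref{thm:extension} says that it also depends only on the bi-Lipschitz type of the complement. This agrees with the characterization of bounded simply connected planar extension domains for $1<p<2$ in \cite{KRZ}, which is a condition on curves in the complement.

The restriction $p=n$ in Theorem \ref{thm:main}(ii) cannot be dropped. By \cite{BA}, a quasisymmetric map of the line can take a compact set of length zero onto a set $A'$ of positive length. In the plane, the first set is removable for $W^{1,1}$. The second is not, as one sees from a function that vanishes in the lower half-plane and has the trace $\chi_{A'}$ from above.

Lemma \ref{lem:holes} relies on the topology of $\R^n$, and the theorem has no counterpart in the general metric spaces of \cite{Lah}. Already in the space $[0,1]$, the set $\{0\}$ is removable while the isometric set $\{1/2\}$ is not.

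Finally, Theorem \ref{thm:main} shows that removability is a property of the metric space $A$ and of $n$ and $p$ alone, but it does not provide an explicit test for this property. Our argument also does not cover $p=\infty$, where \eqref{eq:sparse} has no analogue, or removability for quasiconformal homeomorphisms in dimensions $n\ge3$.

\end{document}
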